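# On measure and dimension of Julia sets for rational maps with large multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ there is a number $M(d)$ with the following property. Let $f$ be a rational map of degree $d$ whose Julia set is not the sphere. If all but finitely many cycles of $f$ have multiplier of modulus greater than $M(d)$, then the Julia set has area zero and upper box dimension less than 2. Nothing is assumed about critical orbits or indifferent cycles. The constant cannot be chosen independently of $d$.

## Introduction

The Julia set $J=J(f)$ of a rational map $f$ is either the sphere $\overline{\mathbb C}$ or nowhere dense. In the second case it can still have Hausdorff dimension 2 [Sh], and even positive area [BC], [AL]. Przytycki [P1] proved that the area is zero if $f$ has no parabolic cycles and satisfies the Collet–Eckmann condition. Under an additional condition of Tsujii he obtained $\mathrm{HD}(J)<2$. Przytycki and Rohde [PR] removed Tsujii's condition and bounded the upper box dimension $\mathrm{BD}(J)$.

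Later work went in two directions, neither containing the other. The first is the topological Collet–Eckmann condition, to which [PR] applies. By [PRS] it says that the multipliers of the cycles in $J$ grow exponentially with the period. A version with parabolic points is treated in [PU].

The second direction weakens the growth along critical orbits, to summability [GS] and then to backward contraction [R], [LS]. Rivera-Letelier and Shen [RS] proved $\mathrm{BD}(J)<2$ for backward contracting maps with $J\ne\overline{\mathbb C}$ which have no indifferent cycles and are expanding away from critical points.

The question behind [P1] came from Kleinian groups, where a limit set other than the sphere has dimension 2 exactly when the finitely generated group is geometrically infinite [BJ]. Such groups have infinitely many closed geodesics of bounded length. We show that dimension 2 forces the corresponding property for rational maps.

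**Notation.** We write $\sigma$ for the chordal distance, $B(x,s)$ for a chordal disc, and $aB$ for the disc concentric with $B$ and of $a$ times its radius. Norms of derivatives and the area Vol are spherical. We consider the condition
$$
\text{only finitely many cycles of } f \text{ have multiplier of modulus at most } M. \tag{0.1}
$$
The union of these cycles is denoted by $Z$.

**Theorem A.** *For every $d\ge2$ there exists $M=M(d)$ such that every rational map of degree $d$ satisfying (0.1), with $J\ne\overline{\mathbb C}$, has*
$$\mathrm{Vol}(J)=0\qquad\text{and}\qquad \mathrm{HD}(J)\le\mathrm{BD}(J)<2 .$$

**Theorem B.** *For every $M$ there is a polynomial with $\mathrm{Vol}(J)>0$ all of whose cycles in $\mathbb C$ have multiplier of modulus greater than $M$.*

Thus exponential growth of the multipliers can be replaced by a constant lower bound, and this bound has to depend on the degree. Parabolic cycles are allowed. The maps of [P1] and [PR] satisfy (0.1) for every $M$, by [PRS]. In Section 3 we check this for the maps of [RS], and give an example belonging to neither class.

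**Remark.** The constant given by the proof is very large, and I do not know its optimal order. The converse of Theorem A is false: quadratic polynomials with a Siegel disc of bounded type have $\mathrm{BD}(J)<2$ [Mc2], and they violate (0.1) by the next theorem.

The main intermediate result says that a small disc can return to itself only with strong expansion.

**Theorem 0.1.** *For every $d\ge 2$ and $r>1$ there exists $M=M(d,r)$ such that the following holds for every $f$ of degree $d$ satisfying (0.1), with $J\neq\overline{\mathbb C}$. There are no Cremer cycles, Siegel discs or Herman rings. Moreover there exist $\Delta>0$ and a continuous function $w\ge0$, vanishing exactly on $Z$, such that for every $n\ge1$ and every disc $D=B(y,s)$ with $0<s\le\Delta w(y)/4$, each component of $f^{-n}(D)$ which meets $D$ has diameter at most $10s/r$.*

The proof uses the sublevel sets of $\sigma(f^n(z),z)/w(z)$. By the minimum principle each of their components contains a periodic point. We take a component which is too long, at the smallest possible scale, and bound the multiplier of its periodic point.

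The conclusion of Theorem 0.1 is modelled on Rivera-Letelier's backward contraction [R], and the extremal choice on the smallest interval argument of real dynamics. Lemmas 1.1 and 1.2 are variants of well-known lemmas, see [Ma], [PR]. Section 2 estimates the set of points without univalent pull-backs, as is done by other means in [PRL] and [RS]. For questions about diverging multipliers in interval dynamics see [SvS].

**Notation.** Const denotes positive constants which may depend on $f$, and $C_d$ constants depending only on $d$. We call a set *small* if its diameter is at most $1/100$. After a rotation of the sphere, $\sigma$ is proportional to the Euclidean distance on a small set, up to a factor $1.001$. The least number of sets of diameter at most $\varepsilon$ covering $X$ is denoted by $N(X,\varepsilon)$.

## 1. Returns of small discs. Proof of Theorem 0.1.

The constants are chosen in the following order. First come $K$ and $m$, depending only on $d$. Next $r\ge100K$ is arbitrary. Then $M=M(d,r)\ge r+1$ is given by Proposition 1.5. Finally $\delta_*\le10^{-3}$ is a positive number, depending on $f$, which is subject to finitely many smallness requirements. We assume (0.1) and $J\ne\overline{\mathbb C}$. Note that $Z$ contains all non-repelling cycles.

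**The weight.** The Fatou set contains a point $a$ with $\inf_{n\ge1}\sigma(f^n(a),a)>0$. Indeed, take a non-periodic point of an attracting or parabolic basin, or a point in a non-periodic preimage of a rotation domain. Rotate the sphere so that $a=\infty$. By equicontinuity there is a closed disc $Q$ around $\infty$ on which $\sigma(f^n(z),z)>\delta_*$ for all $n\ge1$.

For $p\in Z$ let $\mu(p)$ be one plus the number of attracting petals if $p$ is parabolic, and $\mu(p)=1$ otherwise. Then $f^n(z)-z$ vanishes at $p$ to order at most $\mu(p)$, for every $n\geq1$. Put
$$\Pi(z)=\prod_{p\in Z}(z-p)^{\mu(p)},\qquad w=c_0\min\Bigl(|\Pi|,\ \sup_{\mathbb C\setminus Q}|\Pi|\Bigr),$$
with $c_0>0$ so small that $w\le1$ and $w$ is 1-Lipschitz. For $y\notin Z$ write
$$D(y,\rho)=B(y,\rho\,w(y)).$$
On this disc $|w/w(y)-1|<\rho$. In particular it misses $Z$ if $\rho\le1$.

**Chains.** Given $x$, $n\ge0$ and a disc $D\ni f^n(x)$, the *chain* of $D$ is the sequence $W_0=D,W_1,\dots,W_n$, where $W_j$ is the component of $f^{-j}(D)$ containing $f^{n-j}(x)$. Its *criticality* is the number $k$ of indices $j\ge1$ for which $W_j$ contains a critical point. The degree of $f^n:W_n\to D$ is at most $d^k$. If the $W_j$ are pairwise disjoint, then $k\le2d-2$, and the degree is at most $\nu_0:=d^{2d-2}$.

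**Lemma 1.1.** *Let $W$ be simply connected and let $F:W\to B(y,s)$, $s\le1$, be a proper holomorphic map of degree at most $\nu$. Let $E\subset W$ be connected, with $F(E)\subset B(y,\theta s)$ and $\theta<1$. Then the hyperbolic diameter of $E$ in $W$ is bounded in terms of $\nu$ and $\theta$. If $W$ is small, then*
$$W\supset B\bigl(x,\kappa(\nu,\theta)\operatorname{diam}E\bigr)\quad\text{for every }x\in E,$$
*where $\kappa(\nu,\theta)>0$ and $\kappa(\nu,\theta)\to\infty$ as $\theta\to0$.*

**Proof.** In uniformizing coordinates $F$ is a Blaschke product with at most $\nu$ factors. At each point of $E$ one factor has modulus at most $\theta^{1/\nu}$. So the connected set $E$ is covered by $\nu$ hyperbolic discs of radius $\log\frac{1+\theta^{1/\nu}}{1-\theta^{1/\nu}}$. This gives a bound which tends to 0 with $\theta$. The second assertion follows from Koebe's growth and one-quarter theorems. $\square$

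**Lemma 1.2.** *For every $k\ge0$, $\theta<1$ and $\varepsilon>0$ there is $\rho_0>0$ with the following property. If $\rho\le\rho_0$ and the chain of $D(f^n(x),\rho)$ has criticality at most $k$, then all sets in the chain of $D(f^n(x),\theta\rho)$ are simply connected and have diameter less than $\varepsilon$.*

**Proof.** First we show that there is no disc $\Omega$ with $f^{n_l}(\Omega)\subset D(y_l,\rho_l)$ and $\rho_l\to0$. Such an $\Omega$ would lie in the Fatou set and admit a constant limit function. By Sullivan's theorem and the classification of periodic components [Mi], it would be attracted to an attracting or parabolic cycle. The Koenigs, Böttcher or Fatou coordinate then gives, for a suitable $z\in\Omega$ and all large $n$,
$$\operatorname{diam}f^n(\Omega)\ge\mathrm{Const}\;\sigma(f^n(z),p)^{\mu(p)}\ge\mathrm{Const}\;w(f^n(z)),$$
where $p$ is the nearest point of the cycle. This contradicts $\rho_l\to0$.

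Now use induction on $k$. Take $\theta<\theta'<1$, and let $W_j\supset W_j'\supset W_j''$ be the chains for $\rho$, $\theta'\rho$ and $\theta\rho$. We claim that all $W'_j$ are simply connected. This is clear if the criticality is 0. Otherwise let $i$ be the last index for which $W_i$ contains a critical point. By induction $W'_0,\dots,W'_{i-1}$ are simply connected, and so small that each contains at most one critical value. Hence $W'_i$ is simply connected, and so are its subsequent unbranched preimages.

Suppose that $\operatorname{diam}W''_j\ge\varepsilon$ along a sequence of examples with $\rho\to0$. Fix two cycles of period at least 3. Each $W'_j$ misses one of them, because $W_0$ does. So the Riemann maps onto $W_j'$ which send 0 into $W_j''$ form a normal family. By Lemma 1.1 their limits are not constant. Along a subsequence the sets $W_j'$ therefore contain a fixed disc $\Omega$, which we have excluded. $\square$

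Fix $K=K(d)\ge4$ with $\kappa(\nu_0,2/K)\ge3$. Put
$$\alpha=\frac{\log2}{\log K},\qquad A=2+\frac1\alpha,\qquad A'=dA+1,\qquad \Gamma=2(A+A')+1,$$
and fix an integer $m$ such that $\beta:=\log100/\log m\le\alpha/(4\Gamma)$.

Lemmas 1.2 and 1.1, applied to the pull-back of $D(f^n(x),K\rho/2)$, give the following fact.

**(∗)** *Let $E\ni x$ be connected, $f^n(E)\subset D(f^n(x),\rho)$ and $K\rho\le\delta_*$. If the sets in the chain of $D(f^n(x),K\rho)$ are pairwise disjoint, then $B(x,3\operatorname{diam}E)$ is small and is contained in $W_n$.*

**The displacement.** For $n\ge1$ let
$$h_n(z)=\sigma(f^n(z),z)/w(z).$$
On $Q$ we have $h_n>\delta_*$. Write $f^n=P_1/P_2$ in lowest terms. Outside $Q$,
$$\frac1{h_n}=\frac{c_0}2\left|\frac{\Pi}{P_1-zP_2}\right|\sqrt{(1+|z|^2)(|P_1|^2+|P_2|^2)} .$$
So $h_n$ extends continuously to a map $\overline{\mathbb C}\to[0,\infty]$. Its zeros are exactly the fixed points of $f^n$ outside $Z$, and at these points $|(f^n)'|>M$. Away from $Q$ and the zeros, $1/h_n$ is the norm of a holomorphic vector function, hence subharmonic. By the maximum principle, *every component of $\{h_n<\delta\}$, $\delta\le\delta_*$, contains a zero of $h_n$.*

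A *slow return* of time $n$ and scale $\delta\in(0,\delta_*]$ is a pair $(p,E)$, where $p$ is a zero of $h_n$ and $E\ni p$ is a continuum such that
$$h_n\le\delta\ \text{ on }E,\qquad \max_{z\in E}\sigma(z,p)=\delta\,w(p)/r .$$
For such a pair $f^n(E)\subset D(p,2\delta)$. Let $\delta_n$ be the infimum of the scales of slow returns of time $n$, with $\delta_n=\delta_*$ if there are none. Put
$$\Delta_0=\delta_*,\qquad \Delta_n=\min_{1\le t\le n}\delta_t .$$

There are finitely many zeros $p$, and the multiplier $\lambda$ of $f^n$ at each of them satisfies $|\lambda-1|>r$. Hence $\delta_n>0$. If $\delta_n<\delta_*$, the infimum is attained, by passing to a Hausdorff limit. Moreover,
$$
\text{if }\delta\le\delta_n,\text{ each component }G\text{ of }\{h_n<\delta\}\text{ lies in }D(p,\delta/r)\text{ for a zero }p\in G. \tag{1.1}
$$
Otherwise there is a path in $G$ from $p$ to $\partial D(p,\delta/r)$. On it $h_n\le\delta'$ for some $\delta'<\delta$, so an initial piece of it is a slow return of scale $\delta'$.

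**Lemma 1.3.** *(a) Let $4\rho\le\delta_t$. If a connected set $U$ meets $D(y,\rho)$ and $f^t(U)\subset D(y,\rho)$, then*
$$U\subset D(y,2\rho)\qquad\text{and}\qquad\operatorname{diam}U\le10\rho\,w(y)/r. \tag{1.2}$$
*(b) Let $4\rho\le\Delta_n$. If two sets in a chain $W_0,\dots,W_n$ of $D(y,\rho)$ intersect, then $U=f^{n'}(W_n)$ satisfies (1.2) for some $n'<n$.*

**Proof.** (a) On $U\cap D(y,2\rho)$ we have $h_t\le3\rho/(1-2\rho)<4\rho$. Let $G$ be a component of $\{h_t<4\rho\}$ meeting $U\cap D(y,\rho)$. By (1.1), $\operatorname{diam}G\le8\rho\,w(p)/r\le10\rho\,w(y)/r$. Hence $\overline G\subset D(y,2\rho)$. Since $h_t=4\rho$ on $\partial G$, the set $U$ misses $\partial G$. So $U\subset G$.

(b) Let $W_i$ meet $W_j$, with $t=j-i>0$. Part (a) applies to $f^i(W_j)$, and this set equals $f^{n-t}(W_n)$. $\square$

So an intersection in a chain can be cut out, and this makes the image smaller.

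**Lemma 1.4.** *Let $E\ni x$ be connected and $f^n(E)\subset D(f^n(x),\rho)$. Let $q\ge1$ be an integer with $K^q\rho\le\Delta_n/4$. Then $2^q\operatorname{diam}E\le1$, and there exists $n'\le n$ such that*
$$f^{n'}\bigl(B(x,2^q\operatorname{diam}E)\bigr)\subset D(f^{n'}(x),K^q\rho),\qquad f^{n'}(x)\in D(f^n(x),10K^q\rho).$$

**Proof.** Consider the chain of $D(f^n(x),K\rho)$. If two of its sets intersect, Lemma 1.3(b) and $r\ge100K$ give $n_1<n$ with
$$f^{n_1}(x)\in D(f^n(x),2K\rho),\qquad f^{n_1}(E)\subset D(f^{n_1}(x),\rho/2).$$
Replace $(n,\rho)$ by $(n_1,\rho/2)$ and repeat. After finitely many steps the chain consists of disjoint sets. Then (∗) shows that $E_1=B(x,2\operatorname{diam}E)$ is small and $f^{n'}(E_1)\subset D(f^{n'}(x),K\rho)$, where $n'$ is the final time.

Start again with $E_1$ and $K\rho$, and carry out this procedure $q$ times in all. Each move of the centre has the form $y\mapsto y'\in D(y,\epsilon_i)$, where
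$$\sum\epsilon_i\le4(K+\dots+K^q)\rho\le6K^q\rho<1/100.$$
So the total displacement is less than $10K^q\rho\,w(f^n(x))$. $\square$

Taking the largest possible $q$ we obtain, for every connected $E\ni x$,
$$
f^n(E)\subset D(f^n(x),\rho)\quad\Longrightarrow\quad\operatorname{diam}E\le8(\rho/\Delta_n)^\alpha. \tag{1.3}
$$
If no $q\ge1$ is admissible, the right-hand side is at least 2 and there is nothing to prove.

**Proposition 1.5.** *If $M$ is large enough in terms of $d$ and $r$, then $\Delta_n\ge\Delta_{\lfloor n/m\rfloor}/100$ for all $n\ge1$. Consequently*
$$\Delta_n\ge\mathrm{Const}\;n^{-\beta}. \tag{1.4}$$

**Proof.** Let $n$ be the least integer for which the inequality fails. Then $\delta:=\Delta_n=\delta_n<\delta_*/100$, and $\delta_t>100\delta$ for all $1\le t\le n/m$. Take a slow return $(p,E)$ of time $n$ and scale $\delta$. Let $W_0,\dots,W_n$ be the chain of $D(p,8\delta)$ along the orbit of $p$, so that $E\subset W_n$. Fix integers $q$ and $k$, depending only on $d$ and $r$, with
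$$2^q\ge20r,\qquad 40\cdot2^{-k}K^q\le1/20 .$$

**Step 1.** We claim that no critical point $c$ belongs to sets $W_{i_0},\dots,W_{i_k}$ with $i_0<\dots<i_k\le i_0+n/m$.

Suppose it does. The sets $U_l=f^{i_0}(W_{i_l})$ all contain $y=f^{i_0}(c)$. They satisfy $f^{i_{l+1}-i_l}(U_{l+1})=U_l$ and $U_0=D(p,8\delta)\subset D(y,17\delta)$. Since $i_{l+1}-i_l\le n/m$, Lemma 1.3(a) gives inductively $U_l\subset D(y,17\cdot2^{-l}\delta)$. For $n'=n-i_k+i_0$ we get
$$f^{n'}(E)\subset U_k\subset D(f^{n'}(p),\rho),\qquad\rho=40\cdot2^{-k}\delta .$$

Now $K^q\rho\le\delta/20\le\Delta_{n'}/4$, and $2^q\operatorname{diam}E\ge20\delta\,w(p)$. Since $y\in D(p,8\delta)$, Lemma 1.4 gives $n''\geq0$ with
$$f^{n''}(D(p,20\delta))\subset D(p,10\delta).$$
So $n''\ge1$, and $D(p,20\delta)$ contains an attracting periodic point. This is impossible, because that disc misses $Z$.

**Step 2.** By Step 1 the criticality of the chain is at most $k_1=(2d-2)mk$. By Lemma 1.2 the component $W\supset E$ of $f^{-n}(D(p,4\delta))$ is small and simply connected. Since $f^n(E)\subset D(p,2\delta)$, Lemma 1.1 gives
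$$W\supset D(p,\kappa\delta/r),\qquad\kappa=\kappa(d^{k_1},1/2).$$
By the Schwarz lemma $|(f^n)'(p)|\le5r/\kappa$. For $M\ge5r/\kappa$ this contradicts $p\notin Z$. $\square$

**Proof of Theorem 0.1. Step 1.** By (1.1), $h_n\ge\delta_n$ on $Z$. Suppose that $p\in Z$ is irrationally indifferent, with period $l$ and multiplier $\lambda$. Then $h_{jl}(p)=\mathrm{Const}\,|\lambda^j-1|$. By Dirichlet's theorem this is at most $\mathrm{Const}/j$ for infinitely many $j$. As $\beta<1$, this contradicts (1.4). So there are no Cremer cycles or Siegel discs, and $Z\cap J$ consists of repelling and parabolic cycles.

**Step 2.** We record the local behaviour near these cycles. There exist a neighbourhood $O$ of $Z\cap J$ and $C_0>1$ such that every $x\in J\setminus Z$ has a first time $k=k(x)\ge0$ with $f^k(x)\notin O$, and the following hold.

* **(L1)** $w(x)\le C_0w(f^j(x))$ for $0\le j\le k$.
* **(L2)** The branch $g_x$ of $f^{-k}$ sending $f^k(x)$ to $x$ exists on $B(f^k(x),1/C_0)$. It multiplies distances by factors between $w(x)/C_0$ and $C_0w(x)$.
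* **(L3)** $N(\{x\in J\cap B:w(x)\le\varepsilon\},\varepsilon)\le C_0s/\varepsilon$ for every disc $B$ of radius $s\ge\varepsilon$.

On $J\setminus O$ the function $w$ is bounded below. Near a repelling cycle the three properties are immediate in the linearizing coordinate.

Near a parabolic point $p$ use the repelling Fatou coordinates $\Phi$, see [Mi]. They conjugate an iterate of $f$ to $\zeta\mapsto\zeta+1$, and $\Phi'(z)$ is asymptotic to a constant multiple of $(z-p)^{-\mu(p)}$. So $|\Phi'|$ is comparable to $1/w$. The part of $J\setminus\{p\}$ near $p$ lies in left half-strips $|\operatorname{Im}\Phi|\le\mathrm{Const}$, because points with large $|\operatorname{Im}\Phi|$ belong to the parabolic basin. This gives (L1) and (L2). It also shows that each $x\in J$ near $p$ is within $\mathrm{Const}\,w(x)$ of one of the finitely many $C^1$ arcs $\operatorname{Im}\Phi=0$ ending at $p$. This gives (L3).

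For a connected set $E$ and $x\in E\cap J$ put
$$a_j=a_j(E,x)=\sup_{z\in E}\frac{\sigma(f^j(z),f^j(x))}{w(f^j(x))},$$
with $a_j=\infty$ if $f^j(x)\in Z$. Let $x\notin Z$ and $j\le k(x)$. By (L2), the branch $g_x\circ g_{f^j(x)}^{-1}$ of $f^{-j}$ is defined on $D(f^j(x),C_0^{-2})$ and has Lipschitz constant at most $C_0^2w(x)/w(f^j(x))$. Therefore
$$\min(a_0,1)\le C_0^2a_j\qquad\text{for }0\le j\le k(x). \tag{1.5}$$
It follows that for every $n\ge0$
$$\min(a_0,1)\le\mathrm{Const}\,(a_n/\Delta_n)^\alpha. \tag{1.6}$$
Indeed, for $n\le k(x)$ use (1.5). For $n>k(x)$ first apply (1.3) to $f^{k(x)}(E)$, and then use (1.5).

**Step 3.** We prove that $\Delta:=\inf_n\Delta_n>0$. Otherwise there are slow returns $(p,E)$ of time $n$ and arbitrarily small scale $\delta=\delta_n=\Delta_n$. All estimates in this step are for sufficiently small $\delta$. Write $p_j=f^j(p)\in J\setminus Z$ and $a_j=a_j(E,p)$. We have $a_0=\delta/r$ and $a_n\le2\delta$. By (1.6),
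$$a_j\ge\delta^A\qquad\text{for }0\le j\le n. \tag{1.7}$$

Let $T=\lfloor\delta^{-\Gamma}\rfloor$. By (1.4) and the choice of $\beta$, we have $T\le n$ and $\Delta_T\ge\mathrm{Const}\,\delta^{\alpha/4}$. Put $I=\{n-T,\dots,n\}$. Applying (1.6) to $f^i(E)$ we obtain
$$a_i\le\delta^{\alpha/2}\le\Delta_T/16\qquad\text{for }i\in I. \tag{1.8}$$

Next we show that
$$w(p_i)\ge\delta^{A'}\qquad\text{for }i\in I. \tag{1.9}$$
We may assume $p_i\in O$. Suppose first that $p_j\notin O$ for some $0\le j<i$, and take the largest such $j$. By (1.5) and (1.8), $a_{j+1}\le1$. By (L1), $\operatorname{diam}f^{j+1}(E)\le2C_0w(p_i)$. The local degrees of $f$ are at most $d$, so (1.7) gives
$$\mathrm{Const}\;\delta^A\le\operatorname{diam}f^j(E)\le\mathrm{Const}\;w(p_i)^{1/d}.$$
Thus $w(p_i)\ge\mathrm{Const}\,\delta^{dA}$. This case includes $i=n$, since the cycle of $p$ leaves $O$. In the remaining case $p_0,\dots,p_i\in O$, and (L1) gives $w(p_i)\ge w(p_0)/C_0=w(p_n)/C_0$. This proves (1.9).

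The radii $e_i=a_iw(p_i)$, $i\in I$, thus lie in $[\delta^{A+A'},1]$. For each $l$ fix a partition of the sphere into at most $\mathrm{Const}\,4^l$ sets of diameter at most $2^{-l}$. Classify the indices $i\in I$ by the integer $l$ with $2^{-l}<e_i\le2^{1-l}$, and by the element of the $l$-th partition containing $p_i$. There are at most $\mathrm{Const}\,\delta^{-2(A+A')}<T$ classes. So two indices $i<j$ lie in the same class, and
$$f^{j-i}(f^i(E))\subset B(p_i,4e_i)=D(p_i,4a_i).$$
By (1.8), Lemma 1.3(a) applies to $f^i(E)$. It gives $e_i\le\operatorname{diam}f^i(E)\le40e_i/r$, a contradiction.

**Conclusion.** The assertion on components is now Lemma 1.3(a). On an invariant curve in a Herman ring, $\sup h_n$ would be arbitrarily small for suitable $n$. This contradicts (1.1), since $\delta_n\ge\Delta$. $\square$

## 2. Proof of Theorem A.

We use Section 1 with $r=100KR$, where $R=R(d)\ge2$ is chosen at the end of the proof of Proposition 2.4. All discs $B$ in this section are centred in $J$ and have radius at most $10^{-3}$.

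Put $\tau=\Delta/4$. For a connected set $E$ and $x\in E\cap J$ let
$$\psi(E,x)=\min\Bigl(\tau,\ \inf_{j\ge0}a_j(E,x)\Bigr).$$
This measures the smallest forward image of $E$. For a disc we take $x$ to be the centre and write $\psi(B)$. By (1.3), $\psi(B)>0$.

Passing to a smaller disc decreases $\psi$ at most polynomially in the ratio of the radii, while an iterate of bounded degree increases it by the factor $R$. These are the next two lemmas.

**Lemma 2.1.** *If $E\subset LB$ with $L\ge2$, then $\psi(E,x)\le3KL^{1/\alpha}\psi(B)$.*

**Proof.** We may assume $KL^{1/\alpha}\psi(B)<\tau$. Take $\rho>\psi(B)$ with $KL^{1/\alpha}\rho\le\tau$, and put $q=\lceil\log_2L\rceil$. Then $K^q\le KL^{1/\alpha}$. By Lemma 1.4, some iterate $f^{n'}$ maps $LB$ into a disc $D(y,K^q\rho)$. So $a_{n'}(E,x)\le3K^q\rho$. Let $\rho\to\psi(B)$. $\square$

**Lemma 2.2.** *Let $B=B(x,s)$ satisfy $\psi(B)\le\psi_0:=\tau/(KR)$. Then there is an iterate $F$ of $f$ which is at most $d\nu_0$-to-one on $3B$, has at most $2d\nu_0$ critical points there, and satisfies*
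$$\operatorname{diam}F(3B)\le10^{-3},\qquad\psi(F(B),F(x))\ge R\,\psi(B).$$

**Proof.** Write $\psi=\psi(B)$. For large $j$ we have $f^j(B)\supset J$, so $a_j\ge\frac12\operatorname{diam}J>\tau$. Let $l$ be the last integer with $a_l<R\psi$, and consider the chain $W_0,\dots,W_l$ of $D(f^l(x),KR\psi)$. If two of its sets intersected, Lemma 1.3(b) would give $a_{l'}\le20KR\psi/r<\psi$ for some $l'$. So they are disjoint, and $3B\subset W_l$ by (∗).

Put $F=f^{l+1}$. It is at most $d\nu_0$-to-one on $W_l$. Each critical point of $F$ in $W_l$ is mapped by some $f^{l-j}$ to a critical point of $f$ in $W_j$. So there are at most $(2d-2)\nu_0$ of them. Also $\operatorname{diam}F(3B)\le2\tau\operatorname{Lip}(f)\le10^{-3}$, as $\delta_*$ is small. The last inequality follows from the choice of $l$. $\square$

**Lemma 2.3.** *There is $L_0=L_0(d)\ge10$, and for each $L\ge L_0$ there is $L'=L'(d,L)\ge2$, with the following property. Let $F$ be holomorphic and at most $d\nu_0$-to-one on $3B$, with small image, where $B$ has radius $s$. Let $y\in B$ and $\lambda=|F'(y)|$, and suppose that $F$ has no critical points in $B(y,L_0s/L)$. Then $F$ multiplies distances in $B(y,10s/L)$ by factors between $\lambda/2$ and $2\lambda$, and $\operatorname{diam}F(B)\le L'\lambda s/L$.*

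**Proof.** By Cartwright's theorem [H, Ch. 2], the holomorphic functions on the unit disc which are at most $d\nu_0$-to-one, vanish at 0 and have maximum modulus 1 on $|z|\le1/2$ are locally uniformly bounded. Their limits are not constant.

Apply this on $B(y,L_0s/L)$. By Hurwitz's theorem the limits have no critical points. So the derivative is almost constant on a concentric disc of definite relative radius, which gives the first assertion for large $L_0$. Applied on $3B$, the same compactness bounds $\operatorname{diam}F(B)/\operatorname{diam}F(B(y,s/L))$ in terms of $d$ and $L$. $\square$

Put $\rho_1=\psi_0/(2C_0)$. A *good neighbourhood* of $x\in J$ is a set $g(B(f^n(x),\rho_1))$, where $n\ge0$ and $g$ is a univalent branch of $f^{-n}$ with $g(f^n(x))=x$. Its *size* is $|(f^n)'(x)|^{-1}$. Let $Y(B,\varepsilon)$ be the set of points of $J\cap B$ which have no good neighbourhood of size at least $\varepsilon$ contained in $2B$.

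**Proposition 2.4.** *There is a constant $C$ such that for every disc $B$ of radius $s$ and every $0<\varepsilon\le s$,*
$$N(Y(B,\varepsilon),\varepsilon)\le C\,\psi(B)^{-\alpha/2}\,\frac s\varepsilon. \tag{2.1}$$

**Proof.** We use induction on $\lceil\log_L(s/\varepsilon)\rceil$, where $L=L(d)\ge L_0$ is chosen below. Since $\psi\le1$, a large $C$ takes care of the range $s/\varepsilon\le\max(L,C_0)$. So assume that $s/\varepsilon$ is larger.

**Step 1.** Suppose $\psi(B)>\psi_0$. Then $a_0>\psi_0$, so $w\le2s/\psi_0$ on $B$. For $x\in J\cap B\setminus Z$, (L2) shows that $g_x(B(f^{k(x)}(x),\rho_1))$ is a good neighbourhood contained in $2B$, of size at least $w(x)/C_0$. Hence $w\le C_0\varepsilon$ on $Y(B,\varepsilon)$. For large $C$, (2.1) follows from (L3).

**Step 2.** Suppose $\psi(B)\le\psi_0$, and take $F$ from Lemma 2.2. Choose a maximal $s/L$-separated set $\{x_i\}$ in $J\cap B$. The discs $B_i=B(x_i,s/L)$ cover $J\cap B$, and there are at most $C_dL^2$ of them. Call $B_i$ *critical* if $L_0B_i$ contains a critical point of $F$. At most $C_d$ discs are critical. Write $Y_i=Y(B,\varepsilon)\cap B_i$.

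Let $B_i$ be critical. We have $Y_i\subset Y(B_i,\varepsilon)$ and $B\subset2LB_i$. The induction hypothesis and Lemma 2.1 give
$$N(Y_i,\varepsilon)\le C_dL^{1/2}\cdot C\psi(B)^{-\alpha/2}\frac{s}{L\varepsilon}. \tag{2.2}$$

Let $B_i$ be non-critical. Put $\lambda_i=|F'(x_i)|$ and $B_i'=B(F(x_i),2\lambda_is/L)$. By Lemma 2.3,
$$F(B_i)\subset B_i',\qquad 2B_i'\subset F(10B_i),\qquad F(B)\subset L'B_i'.$$
In particular the radius of $B_i'$ is at most $10^{-3}$. Let $x\in J\cap B_i$. A good neighbourhood of $F(x)$ in $2B_i'$, of size at least $2\lambda_i\varepsilon$, pulls back to a good neighbourhood of $x$ in $10B_i\subset2B$, of size at least $\varepsilon$. Therefore
$$F(Y_i)\subset Y(B_i',2\lambda_i\varepsilon).$$

By Lemmas 2.1 and 2.2, $\psi(B_i')\ge R\psi(B)/(3KL'^{1/\alpha})$. Apply the induction hypothesis to $B'_i$ and $2\lambda_i\varepsilon$. Pulling the covering back, we get sets of diameter at most $4\varepsilon$, which we subdivide. This gives
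$$N(Y_i,\varepsilon)\le C_dL'^{1/2}R^{-\alpha/2}\cdot C\psi(B)^{-\alpha/2}\frac{s}{L\varepsilon}. \tag{2.3}$$

**Conclusion.** The sum of (2.2) and (2.3) over all $i$ is at most the right-hand side of (2.1) multiplied by
$$C_d\bigl(L^{-1/2}+L\,L'^{1/2}R^{-\alpha/2}\bigr).$$
Neither $C_d$ nor $L'$ depends on $R$. Choose first $L$ and then $R$, both depending only on $d$, so that this factor is at most 1. $\square$

**Proof of Theorem A.** Take $M=M(d,100KR)$. For $0<\eta\le10^{-3}$ and $x\in J$, let $u_\eta(x)$ be the supremum of the sizes of good neighbourhoods of $x$ of diameter at most $4\eta$. Put $u_\eta(x)=0$ if there are none. Cover $J$ by finitely many discs of radius $\eta$. Proposition 2.4 gives
$$N(\{u_\eta<\varepsilon\},\varepsilon)\le C_\eta/\varepsilon\qquad\text{for }\varepsilon\le\eta. \tag{2.4}$$

By Koebe's theorem there is $c_1>0$, independent of $\eta$, with the following property. A small good neighbourhood of $x$ of size $u$ contains $B(x,5c_1u)$, and on this disc the corresponding iterate $f^n$ multiplies distances by factors between $1/(2u)$ and $2/u$. In particular $u_\eta\le\mathrm{Const}\,\eta$.

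**Step 1. The area.** This is the density argument of [P1]. By (2.4) the set $\{u_\eta=0\}$ has area zero for every $\eta$. So almost every $x\in J$ has good neighbourhoods of arbitrarily small diameter. Since $J$ is compact and nowhere dense, every disc of radius $c_1/2$ contains a disc of definite radius in the Fatou set. Pulling such discs back, we see that $x$ is not a density point of $J$. Hence $\mathrm{Vol}(J)=0$.

**Step 2. The dimension.** For each $x$ with $u_\eta(x)>0$ choose a good neighbourhood of diameter at most $4\eta$ and of size $u(x)>u_\eta(x)/2$. Put $V_x=B(x,c_1u(x))$. By Vitali's covering lemma there are pairwise disjoint discs $V_{x_i}$ such that each $V_x$ lies in some $5V_{x_i}$ with $u_i:=u(x_i)\ge u(x)/2$.

The points $x_i$ with $\varepsilon\le u_i<2\varepsilon$ are $c_1\varepsilon$-separated and lie in $\{u_\eta<4\varepsilon\}$. By (2.4) their number is $O(1/\varepsilon)$ as $\varepsilon\to0$. Hence
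$$\sum_iu_i^t<\infty\qquad\text{for every }t>1. \tag{2.5}$$

For every $\varepsilon$, the set $J$ is covered by $\{u_\eta<4\varepsilon\}$ and the discs $5V_{x_i}$ with $u_i\ge\varepsilon$. The iterate corresponding to $x_i$ maps $J\cap5V_{x_i}$ into $J$ with the distortion described above. So for $\varepsilon\le\eta/4$,
$$N(J,\varepsilon)\le\frac{C'_\eta}\varepsilon+C_1\sum_{u_i\ge\varepsilon}N(J,\varepsilon/u_i), \tag{2.6}$$
where $C_1$ is an absolute constant.

By disjointness, $\sum u_i^2\le\mathrm{Const}\,\mathrm{Vol}\{z:\operatorname{dist}(z,J)\le4\eta\}$. By Step 1 this tends to 0 with $\eta$. Fix $\eta$ so that $C_1\sum u_i^2\le1/4$ and all $u_i\le1/2$. By (2.5) and dominated convergence there is $t\in(1,2)$ with $C_1\sum u_i^t\le1/2$.

Choose $C_2\ge2C'_\eta$ so that $N(J,\varepsilon)\le C_2\varepsilon^{-t}$ for $\eta/4\le\varepsilon\le1$. In (2.6) we have $2\varepsilon\le\varepsilon/u_i\le1$. So induction over dyadic ranges of $\varepsilon$ extends this inequality to all $\varepsilon\le1$. Thus $\mathrm{BD}(J)\le t<2$. $\square$

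## 3. Examples. Proof of Theorem B.

We use two standard facts. First, a quasiconformal conjugacy changes $\log|\lambda|$, for the multiplier $\lambda$ of a repelling cycle, by a bounded factor. The second is the following.

**(∗∗)** *If a compact set $X\subset J$ misses the closure of the forward orbits of the critical values, then for each $M$ only finitely many cycles meeting $X$ have multiplier of modulus at most $M$.*

Indeed, all branches of $f^{-n}$ exist on discs of a fixed radius centred in $X$. By Fatou's shrinking lemma their derivatives at the centres tend to 0 uniformly as $n\to\infty$.

We recall the definitions of [RS]. For a critical point $c\in J$ let $\widetilde B(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing $c$. The map is *backward contracting* if the following holds for every $b>1$ and all sufficiently small $\delta$: each component of $f^{-n}(\widetilde B(c,b\delta))$, $n\ge0$, within distance $\delta$ of a critical value has diameter less than $\delta$. It is *expanding away from critical points* if it is uniformly expanding on every compact forward invariant subset of $J$ without critical points.

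**Proposition 3.1.** *A backward contracting map which is expanding away from critical points satisfies (0.1) for every $M$.*

**Proof.** Only finitely many cycles lie outside $J$. For a cycle in $J$ of period $n$, let $\delta$ be the largest number such that the cycle misses all the sets $\widetilde B(c,\delta)$. The cycles with $\delta$ bounded below lie in an expanding set, so their multipliers tend to infinity with $n$.

Now let $b$ be large and $\delta$ small, and take a point $p\in\partial\widetilde B(c,\delta)$ of the cycle. Let $W_0,\dots,W_n$ be the successive pull-backs of $\widetilde B(c,b\delta)$ along the cycle. Suppose that some $W_j$, $j\ge1$, contains a critical point $c'$. Then $\operatorname{diam}W_{j-1}<\delta$. So $c'\in J$ and $W_j\subset\widetilde B(c',\delta)$, contrary to the choice of $\delta$. Hence $f^n:W_n\to W_0$ is univalent.

Since $f(p)\in W_{n-1}$, we also have $\operatorname{diam}W_{n-1}<\delta$, so $W_n\subset\widetilde B(c,2\delta)$. By the Schwarz lemma $|(f^n)'(p)|\ge\mathrm{Const}\;b^{1/d}$. $\square$

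**Remark 3.2.** There is a polynomial satisfying (0.1) for every $M$ which is not topologically Collet–Eckmann, and which has a non-precritical critical value $v\in J$ with $\liminf|(f^n)'(v)|=0$. By [LS, Theorem B] it is not backward contracting either.

Let $q(z)=z^2+c$ be the Fibonacci polynomial [LM]. It is summable but not Collet–Eckmann, and it satisfies the assumptions of Proposition 3.1, see [RS, §2.1]. For quadratic polynomials the Collet–Eckmann condition is equivalent to its topological version [P2]. So by [PRS], $q$ has repelling cycles with arbitrarily small Lyapunov exponents. By Baire's theorem there is $y\in J(q)$ with $0<|q^n(y)|<e^{-n^2}$ for infinitely many $n$.

Take a large disc $V$ centred at 0, put $V_1=q^{-1}(V)$, and take a disc $V_2\Subset V\setminus\overline{V_1}$. Extend $q|_{V_1}$ by a double covering $V_2\to V$ branched over $y$. By the straightening theorem ([DH]; see [LM] for several discs), this map is conjugate, by a quasiconformal $\varphi$, to a quartic polynomial $f$ near its filled Julia set. The third critical point of $f$ escapes.

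Each cycle of $f$ in $\mathbb C$ lies in $\varphi(J(q))$ or meets $\varphi(V_2)$. So Proposition 3.1 and (∗∗) give (0.1). The small Lyapunov exponents persist under $\varphi$. Since $\varphi$ is Hölder continuous, $v=\varphi(y)$ has the stated property.

**Proof of Theorem B.** By [AL] there is an infinitely renormalizable quadratic polynomial $q$, with stationary primitive combinatorics and a priori bounds, such that $\mathrm{Vol}(J(q))>0$. All its cycles in $\mathbb C$ are repelling. Such a polynomial is hybrid equivalent to a quadratic-like fixed point $g$ of renormalization [Mc1]. Thus $g^P(z)=\xi g(z/\xi)$ near $\xi J(g)$, for some $P\ge2$ and $0<|\xi|<1$, where 0 is the critical point.

The sets $g^i(\xi J(g))$, $0\le i<P$, are pairwise disjoint. Their union $S$ contains the closure of the critical orbit. A cycle which stays sufficiently close to $S$ has a point which never leaves the domain of the renormalization, so the cycle lies in $S$. By (∗∗), transferred to $g$ by the conjugacy, the multipliers of the cycles missing $\xi J(g)$ tend to infinity.

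Every cycle of $g$ meets $\xi^nJ(g)$ for a largest $n\ge0$. After rescaling, it has the same multiplier as a cycle missing $\xi J(g)$, and $P^n$ times the period of that cycle. Returning to $q$, we obtain two conclusions. All multipliers of cycles in $\mathbb C$ have modulus at least some $\lambda_0>1$. Those of modulus at most $M$ belong to cycles whose periods have the form $jP^n$ with $j\le j(M)$.

Let $k>\max(P,j(M))$ be a prime with $\lambda_0^k>M$, and put $f=q^k$. Then $J(f)=J(q)$. Consider a cycle of $q$ in $\mathbb C$ with multiplier $\lambda$. If its period is not divisible by $k$, its multiplier under $f$ is $\lambda^k$. Otherwise it splits into cycles of $f$ with multiplier $\lambda$, and $|\lambda|>M$ by the choice of $k$. In both cases the modulus exceeds $M$. $\square$

## References

[AL] A. Avila, M. Lyubich, Lebesgue measure of Feigenbaum Julia sets, *Ann. of Math.* 195 (2022).

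[BJ] C. Bishop, P. Jones, Hausdorff dimension and Kleinian groups, *Acta Math.* 179 (1997).

[BC] X. Buff, A. Chéritat, Quadratic Julia sets with positive area, *Ann. of Math.* 176 (2012).

[DH] A. Douady, J. H. Hubbard, On the dynamics of polynomial-like mappings, *Ann. Sci. École Norm. Sup.* 18 (1985).

[GS] J. Graczyk, S. Smirnov, Non-uniform hyperbolicity in complex dynamics, *Invent. Math.* 175 (2009).

[H] W. K. Hayman, *Multivalent Functions*, 2nd ed., Cambridge, 1994.

[LS] H. Li, W. Shen, On non-uniformly hyperbolicity assumptions in one-dimensional dynamics, arXiv:0911.0464.

[LM] M. Lyubich, J. Milnor, The Fibonacci unimodal map, *J. Amer. Math. Soc.* 6 (1993).

[Ma] R. Mañé, On a theorem of Fatou, *Bol. Soc. Brasil. Mat.* 24 (1993).

[Mc1] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton, 1996.

[Mc2] C. McMullen, Self-similarity of Siegel disks and Hausdorff dimension of Julia sets, *Acta Math.* 180 (1998).

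[Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton, 2006.

[P1] F. Przytycki, On measure and Hausdorff dimension of Julia sets for holomorphic Collet–Eckmann maps, arXiv:math/9509221.

[P2] F. Przytycki, Hölder implies Collet–Eckmann, *Astérisque* 261 (2000).

[PRL] F. Przytycki, J. Rivera-Letelier, Statistical properties of topological Collet–Eckmann maps, *Ann. Sci. École Norm. Sup.* 40 (2007).

[PRS] F. Przytycki, J. Rivera-Letelier, S. Smirnov, Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps, *Invent. Math.* 151 (2003).

[PR] F. Przytycki, S. Rohde, Porosity of Collet–Eckmann Julia sets, *Fund. Math.* 155 (1998).

[PU] F. Przytycki, M. Urbański, Porosity of Julia sets of non-recurrent and parabolic Collet–Eckmann rational functions, *Ann. Acad. Sci. Fenn. Math.* 26 (2001).

[R] J. Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, *Ergodic Theory Dynam. Systems* 27 (2007).

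[RS] J. Rivera-Letelier, W. Shen, Statistical properties of one-dimensional maps under weak hyperbolicity assumptions, *Ann. Sci. École Norm. Sup.* 47 (2014).

[SvS] W. Shen, S. van Strien, Recent developments in interval dynamics, *Proc. ICM*, Seoul, 2014.

[Sh] M. Shishikura, The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets, *Ann. of Math.* 147 (1998).
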